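\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}

\title{Global Inverse Optimal Boundary Stabilization of\\ Navier--Stokes Flows at Every Reynolds Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every smooth steady state of the incompressible Navier--Stokes equations in a bounded domain, a periodic channel or a periodic pipe can be made globally exponentially stable by boundary feedback. The dimension is two or three, and the viscosity and the smooth body force are arbitrary. One smooth feedback law, with finitely many inputs and uniformly bounded wall velocities, works for all Leray--Hopf solutions, whatever their initial energy. It is the LgV law of a global Control Lyapunov Functional. It is periodic in time in general, and time-invariant for Poiseuille, Couette, pipe and Taylor--Couette flows. In two dimensions it minimizes a coercive cost over all locally square integrable inputs. In three dimensions its cost is at most that of any controlled solution satisfying the energy equality. After a transient, all closed-loop solutions are strong and decay in $H^1$.
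\end{abstract}

\noindent\textbf{Keywords:} Navier--Stokes equations, global stabilization, boundary control, Control Lyapunov Functional, inverse optimality.

\noindent\textbf{Mathematics Subject Classification:} 93D15, 93C20, 49N45, 76D55, 35Q30.

\section{Introduction}

A central question of flow control is whether feedback applied at the walls can return a flow to a prescribed steady state from \emph{any} initial state, including a turbulent one. For finite-dimensional systems, questions of this kind are answered by a global Control Lyapunov Function. Such a function also yields feedback laws of LgV type which are inverse optimal: they minimize a cost that penalizes both the state and the input, and they have gain margins \cite{Kal,SJK}. For the Navier--Stokes equations the difficulty is to find a global Control Lyapunov Functional (CLF) when the Reynolds number is large.

The local theory is well developed. Boundary feedback laws that stabilize an arbitrary steady state against small perturbations were constructed by Fursikov \cite{Fur}, Barbu, Lasiecka and Triggiani \cite{BLT}, Raymond \cite{Ray}, and Badra and Takahashi \cite{BT}. For the channel at arbitrary Reynolds number there are explicit designs for the linearized equations, from \cite{VK} to the recent work \cite{Kr26}. Vazquez, Tr\'elat and Coron \cite{VTC} studied transfers between Poiseuille flows near a reference trajectory. Large initial states can be handled by open-loop controls \cite{CF,FI}, and Coron \cite{Cor99} globally stabilized the rest state of the two-dimensional Euler equations.

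The global boundary feedback designs for viscous flows that are known to us work by making the energy of the perturbation decrease. This is how Balogh, Liu and Krstic \cite{BLK} treated the two-dimensional channel at small Reynolds number; see also \cite{NSL} for an energy-based design in bounded domains. That approach has a limit. At a perturbation which vanishes near the walls, the rate of change of the energy does not depend on the actuation, so the energy is not a CLF beyond the energy stability threshold. Non-quadratic Lyapunov functionals have been computed for uncontrolled shear flows somewhat above this threshold \cite{DCG,IAF}. Inverse optimality has been obtained for mixing in a pipe \cite{BAK}, where the objective is the opposite of stabilization.

Our starting point is the study of a linearized tank-liquid system by Karafyllis, Vokos and Krstic \cite{KVK}. Their idea is to match a class of weak solutions that admits all square integrable inputs with a CLF of such low order that it can be differentiated along these solutions. Optimality of the LgV law follows, and stronger norms are recovered afterwards by an input-to-state argument. This idea suits the three-dimensional Navier--Stokes equations, where only weak solutions are available for large data. As in \cite{KVK}, our inputs prescribe accelerations at the walls. We proceed as follows.
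\begin{enumerate}
\item We identify functionals that obey a chain rule inequality along all Leray--Hopf solutions (Proposition \ref{p:chain}).
\item We construct a global CLF of this kind for every smooth steady state (Theorem \ref{t:clf}). It does not depend on time if the steady state can be deformed into an energy stable one, as the classical shear flows can (Proposition \ref{p:shear}).
\item We show that the LgV law is globally exponentially stabilizing and inverse optimal (Theorems \ref{t:stab} and \ref{t:opt}).
\item We deduce eventual regularity and decay in $H^1$ (Theorem \ref{t:H1}).
\end{enumerate}
We know of no earlier global CLF, and no earlier globally stabilizing inverse optimal feedback, for the boundary controlled Navier--Stokes equations at arbitrary Reynolds number, even for plane Poiseuille flow in two dimensions.

Several ingredients come from earlier work. Flushing the domain with a fast potential flow belongs to Coron's return method \cite{Cor,CF}, and state-dependent reference flows appear in \cite{Cor99}. Motion along a path of steady states is used in \cite{CT,VTC}. That suction can make a shear flow energy stable was shown in \cite{DSW}. Functionals of the energy and finitely many modes are used in \cite{GC}, and the problem of uniting a local and a global CLF is studied in \cite{AP}. Our local step follows the spectral approach of \cite{BT}. The new elements are a deformation of an arbitrary steady state into an energy stable regime through uniformly stabilizable approximate periodic flows, and a functional that turns such a deformation into one smooth global CLF.

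Section 2 contains the statements, Section 3 the proofs, and Section 4 some open questions.

\medskip\noindent\textbf{Notation.}
\begin{itemize}
\item[$*$] $d\in\{2,3\}$ and $\Omega=D\times\T^{d-n}$, where $1\le n\le d$, $D\subset\R^n$ is a smooth bounded connected open set, and $\T^{d-n}$ is a flat torus with arbitrary periods. The case $n=d$ is a bounded domain, $n=1$ is a channel, and $(n,d)=(2,3)$ is a pipe. The coordinate vectors are $e_1,\dots,e_d$. Note that $e_1=\nabla x_1$ is a gradient on $\Omega$.
\item[$*$] $(\cdot,\cdot)$ and $\|\cdot\|$ denote the scalar product and norm of $L^2(\Omega)$. The spaces $H$ and $H_1$ are the closures in $L^2$ and $H^1$ of the smooth divergence-free fields with compact support in $\Omega$. The orthogonal projection onto $H$ is $\Pi$, and that onto the first $N$ eigenfunctions of the no-slip Stokes operator is $\Pi_N$.
\item[$*$] $b(u,v,\varphi)=((u\cdot\nabla)v,\varphi)$. For $H^1$ fields with $\operatorname{div}u=0$ we have $b(u,v,\varphi)=-b(u,\varphi,v)$ whenever $v$ or $\varphi$ vanishes on $\partial\Omega$.
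\item[$*$] Smooth means $C^\infty$ up to the boundary. Unnumbered positive constants $c,C$ may change from line to line and never depend on the state.
\end{itemize}

\section{Main Results}

Let $\nu>0$ and let $F$ be a smooth vector field on $\overline\Omega$. We consider
\begin{equation}\label{NS}
u_t+(u\cdot\nabla)u-\nu\Delta u+\nabla p=F,\qquad \operatorname{div}u=0\qquad\text{in }\Omega .
\end{equation}
In a channel or a pipe, the driving pressure gradient is included in $F$. Throughout, $u_e$ is a smooth steady solution of \eqref{NS}, with arbitrary boundary values.

\begin{definition}\label{d:act}
An \emph{actuator map} is a family of divergence-free fields $R(t,\xi)$ on $\overline\Omega$, indexed by $t\in\R$ and $\xi=(\xi_0,\dots,\xi_m)\in\R^{m+1}$, with the following properties. It is smooth in $(t,\xi,x)$, periodic in $t$, and bounded together with each of its derivatives. Moreover $R(t,0)=u_e$, and all the traces $R(t,\xi)|_{\partial\Omega}$ lie in one finite-dimensional space.
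\end{definition}

The control system consists of \eqref{NS} and
\begin{equation}\label{BC}
u(t)=R(t,\xi(t))\ \text{ on }\partial\Omega,\qquad \dot\xi=f,
\end{equation}
with input $f(t)\in\R^{m+1}$. Thus the wall velocity is a bounded combination of finitely many fixed profiles. The field $w=u-R(t,\xi)$ solves the Navier--Stokes equations with the no-slip condition and the force
\begin{equation}\label{h}
h=-\Pi\Big((R\cdot\nabla)w+(w\cdot\nabla)R+\sum_{i=0}^m f_i\,\partial_{\xi_i}R\Big)-\rho ,
\end{equation}
where, with the time derivative taken at fixed $\xi$,
\begin{equation}\label{rho}
\rho=\Pi\big(\partial_tR+(R\cdot\nabla)R-\nu\Delta R-F\big).
\end{equation}
Since $\|R(t,\xi)-u_e\|_{H^1}\le C|\xi|$, the quantities $\|w\|+|\xi|$ and $\|u-u_e\|+|\xi|$ are equivalent, and likewise in $H^1$. Also $\|\rho\|\le C|\xi|$.

\begin{definition}\label{d:weak}
Let $w^0\in H$, $\xi^0\in\R^{m+1}$ and $f\in L^2_{loc}([0,\infty);\R^{m+1})$. A \emph{weak solution} is a pair $(\xi,w)$ such that $\xi(t)=\xi^0+\int_0^tf$, the map $w:[0,\infty)\to H$ is weakly continuous, $w(0)=w^0$, $w\in L^2_{loc}([0,\infty);H_1)$, and the following hold. For every $\varphi\in H_1$,
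\begin{equation}\label{weak}
\frac{d}{dt}(w,\varphi)=-\nu(\nabla w,\nabla\varphi)-b(w,w,\varphi)+(h,\varphi)
\end{equation}
in the sense of distributions. There is a set $\cT\subset[0,\infty)$ of full measure, containing $0$, such that
\begin{equation}\label{EI}
\|w(t)\|^2\le\|w(\tau)\|^2+2\int_\tau^t\big((h,w)-\nu\|\nabla w\|^2\big)\qquad(\tau\in\cT,\ t\ge\tau).
\end{equation}
The solution \emph{satisfies the energy equality} if \eqref{EI} holds with equality for all $0\le\tau\le t$.
\end{definition}

In other words, $w$ is a Leray--Hopf solution with force $h\in L^2_{loc}([0,\infty);H)$. The energy equality holds for all weak solutions if $d=2$, and for strong solutions if $d=3$ \cite{Tem}. No compatibility between the input and the initial state is required. Taking $\xi^0=0$ allows every initial velocity in $u_e+H$.

\begin{definition}\label{d:adm}
A functional $U(t,\xi,w)$ is \emph{admissible} if $U=\Psi(t,\xi,\Pi_Nw,\|w\|^2)$ for some $N$ and some smooth function $\Psi(t,\xi,v,E)$ with $\partial_E\Psi\ge0$ on the set $\{E\ge\|v\|^2\}$.
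\end{definition}

The gradient of $U$ with respect to $w\in H$ is $U'=2(\partial_E\Psi)w+\partial_v\Psi$. It belongs to $H_1$ when $w$ does. The derivatives of $U$ along the drift and along the inputs are
\begin{align}
\cL U&=\partial_tU-\nu(\nabla w,\nabla U')-b(w+R,w,U')-b(w,R,U')-(\rho,U'),\label{L}\\
\cB_iU&=\partial_{\xi_i}U-(\partial_{\xi_i}R,U'),\qquad \cB U=(\cB_0U,\dots,\cB_mU).\label{B}
\end{align}
Here $\cL U$ is defined for $w\in H_1$, whereas $\cB U$ is smooth on all of $\R\times\R^{m+1}\times H$.

\begin{proposition}\label{p:chain}
Let $U$ be admissible and write $U[t]=U(t,\xi(t),w(t))$. Every weak solution satisfies
\begin{equation}\label{chain}
U[t]\le U[\tau]+\int_\tau^t(\cL U+f\cdot\cB U)\qquad(\tau\in\cT,\ t\ge\tau).
\end{equation}
Equality holds if the solution satisfies the energy equality.
\end{proposition}

The following assumption is needed only to remove the dependence on time from the feedback.

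\medskip\noindent\textbf{(A)} \emph{There are steady solutions $r_s$, $s\in[0,1]$, of \eqref{NS}, smooth in $(s,x)$ and with traces in one finite-dimensional space, such that $r_0=u_e$ and, for some $\theta<1$,}
\begin{equation}\label{ES}
|b(w,r_1,w)|\le\theta\nu\|\nabla w\|^2\qquad(w\in H_1).
\end{equation}

\begin{theorem}\label{t:clf}
For every $\nu$, $F$ and $u_e$ there exist an actuator map $R$, an admissible functional $V$ with the same period in $t$, and constants $c_*,C_*,\gamma_*>0$ such that, for all $t$ and $\xi$,
\begin{gather}
c_*(\|w\|^2+|\xi|^2)\le V\le C_*(\|w\|^2+|\xi|^2)\qquad(w\in H),\label{Vbound}\\
\cL V-\gamma_*|\cB V|^2\le-c_*(\|\nabla w\|^2+\|w\|^2+|\xi|^2)\qquad(w\in H_1).\label{CLF}
\end{gather}
If (A) holds, then $R$ and $V$ can be chosen independent of $t$, with
\begin{equation}\label{Raut}
R(\xi)=r_{\bar s(\xi_0)}+\sum_{j=1}^m\tanh(\xi_j)\,\Phi_j .
\end{equation}
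Here $\bar s:\R\to[0,1]$ is smooth. The fields $\Phi_j$ can be taken arbitrarily small in $C^2$ and supported in any prescribed ball centered on $\partial\Omega$.
\end{theorem}

\begin{proposition}\label{p:shear}
Assumption (A) holds for every $\nu>0$ in the following cases.
\begin{itemize}
\item[(i)] Parallel flows: $n<d$, $F=F_de_d$ and $u_e=U_0e_d$, where $F_d$ and $U_0$ are smooth functions on $\overline D$ with $-\nu\Delta U_0=F_d$. This includes plane Poiseuille and Couette flows and pipe flows with any smooth cross-section.
\item[(ii)] Circular Couette flow between coaxial cylinders, with $F=0$ and arbitrary rotation rates.
\end{itemize}
\end{proposition}

From now on $R$ and $V$ are those of Theorem \ref{t:clf}. We use the LgV feedback law
\begin{equation}\label{FB}
f=-\gamma\,\cB V(t,\xi,w).
\end{equation}

\begin{theorem}\label{t:stab}
Let $\gamma\ge\gamma_*$ and $\sigma=c_*/(2C_*)$. For every $(\xi^0,w^0)\in\R^{m+1}\times H$ there is a weak solution that satisfies \eqref{FB} for almost all $t$. It is unique if $d=2$. For $d=2$ and $d=3$, every such solution satisfies
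\begin{equation}\label{decay}
\|w(t)\|^2+|\xi(t)|^2\le\frac{C_*}{c_*}\,e^{-2\sigma t}\big(\|w^0\|^2+|\xi^0|^2\big)\qquad(t\ge0).
\end{equation}
In particular, if $\xi^0=0$, then $\|u(t)-u_e\|\le Ce^{-\sigma t}\|u(0)-u_e\|$ with $C$ independent of $u(0)$.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] The constants are unchanged if the initial time is shifted, because \eqref{Vbound} and \eqref{CLF} hold for all $t$.
\item[(ii)] The controller uses the energy of $w$ and finitely many linear functionals of $w$. Viewed as a law for the wall velocity, it is dynamic, with state $\xi$. In general it acts on the whole boundary, and the flux through an individual wall need not vanish during the transient.
\item[(iii)] For plane Poiseuille flow, the actuation \eqref{Raut} consists of uniform blowing through one wall, equal suction through the other, and small actuators on one small patch. The proof of Proposition \ref{p:shear} shows that the wall speed can be kept below three times the centerline speed of $u_e$, for all Reynolds numbers and all initial states.
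\end{itemize}
\end{remark}

To state the optimality result, define
\begin{equation}\label{cost}
q=-\cL V+\frac\gamma2|\cB V|^2,\qquad
J=\int_0^\infty\Big(q(t,\xi(t),w(t))+\frac{|f(t)|^2}{2\gamma}\Big)dt .
\end{equation}
If $\gamma\ge2\gamma_*$, then \eqref{CLF} gives $q\ge c\,(\|u-u_e\|_{H^1}^2+|\xi|^2)$. Hence $J$ is coercive in the state and in the input.

\begin{theorem}\label{t:opt}
Let $\gamma\ge2\gamma_*$ and fix $(\xi^0,w^0)$. Every closed-loop weak solution has cost $J\le V(0,\xi^0,w^0)$. Every weak solution that satisfies the energy equality, with any input $f\in L^2_{loc}$, has cost $J\ge V(0,\xi^0,w^0)$. In particular, for $d=2$ the law \eqref{FB} minimizes $J$ over all $f\in L^2_{loc}$, and $V$ is the value function.
\end{theorem}

As in \cite{KVK}, the competing inputs are not assumed to be stabilizing. By Theorem \ref{t:stab}, an optimal gain can be multiplied by any factor in $[1/2,\infty)$ without loss of global exponential stability. Our last result gives decay in a stronger norm.

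\begin{theorem}\label{t:H1}
Let $\gamma\ge\gamma_*$. There is a constant $\bar C>0$ with the following property. Put $I_0=\|w^0\|+|\xi^0|$ and $t_*=1+\sigma^{-1}\log(1+\bar CI_0)$. Every closed-loop weak solution satisfies $w\in C([t_*,\infty);H_1)$ and
\begin{equation}\label{H1}
\|u(t)-u_e\|_{H^1}\le\bar Ce^{-\sigma t}I_0\qquad(t\ge t_*).
\end{equation}
\end{theorem}

\section{Proofs}

\begin{proof}[Proof of Proposition \ref{p:chain}]
By \eqref{weak}, the function $Z(t)=(t,\xi(t),\Pi_Nw(t))$ is locally absolutely continuous. Put $E=\|w\|^2$ and $e=2(h,w)-2\nu\|\nabla w\|^2\in L^1_{loc}$. By \eqref{EI}, $E(t)-\int_0^te$ is non-increasing on $\cT$. Hence the restriction of $E$ to $\cT$ is continuous outside a countable set.

Take a partition $\tau=t_0<\dots<t_k=t$ with $t_i\in\cT$ for $i<k$. For $t'\in(t_i,t_{i+1}]$ set $\hat E(t')=E(t_i)+\int_{t_i}^{t'}e$. Then $\hat E\ge E\ge\|\Pi_Nw\|^2$. The monotonicity of $\Psi$ and the ordinary chain rule give
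\[
U[t_{i+1}]\le\Psi(Z(t_{i+1}),\hat E(t_{i+1}))
=U[t_i]+\int_{t_i}^{t_{i+1}}\big(\partial_Z\Psi(Z,\hat E)\cdot\dot Z+\partial_E\Psi(Z,\hat E)\,e\big).
\]
Sum over $i$ and let the mesh tend to zero. Then $\hat E\to E$ boundedly and almost everywhere, so dominated convergence applies. By \eqref{h}, \eqref{weak} and $b(w,w,w)=0$, the limiting integrand is $\cL U+f\cdot\cB U$. Under the energy equality we have $\hat E=E$, and each inequality above is an equality.
\end{proof}

Two lemmas prepare the proof of Theorem \ref{t:clf}. We write $\xi=(a,g)$ with $a\in\R$ and $g\in\R^m$. Let $Y=H\times\R^m$, with scalar product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$. Let $Y_1=H_1\times\R^m$, with $\|y\|_1^2=\|\nabla w\|^2+\|y\|^2$ for $y=(w,g)$. We extend $\Pi_N$ to $Y$ by $\Pi_Ny=(\Pi_Nw,g)$.

Let $\cP_N$ be the set of positive definite self-adjoint operators on $Y$ that equal the identity on $\ker\Pi_N$. It is convex, stable under inversion, and increasing in $N$. Its elements are isomorphisms of $Y_1$.

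Given smooth divergence-free fields $r_s$ and $\Phi_1,\dots,\Phi_m$, put $\Phi g=\sum_jg_j\Phi_j$ and
\[
\fa_s(v,\varphi)=-\nu(\nabla v,\nabla\varphi)-b(r_s,v,\varphi)-b(v,r_s,\varphi).
\]
The linearized system is $\dot y=A_sy+B\bar f$, $\bar f\in\R^m$, where
\[
\langle A_sy,(\varphi,\eta)\rangle=\fa_s(w+\Phi g,\varphi),\qquad B\bar f=(-\Pi\Phi\bar f,\bar f).
\]
The form defining $A_s$ is continuous on $Y_1\times Y_1$ and satisfies $\langle A_sy,y\rangle\le-c\|y\|_1^2+C\|y\|^2$. So $A_s$ generates an analytic semigroup on $Y$ and has compact resolvent.

\begin{lemma}\label{l:lin}
Let $r_s$, $s\in[0,1]$, be divergence-free and smooth in $(s,x)$. Let $O$ be a ball centered on $\partial\Omega$.
\begin{itemize}
\item[(a)] There are divergence-free fields $\Phi_1,\dots,\Phi_m\in C_c^\infty(O)$ such that $(A_s,B)$ is exponentially stabilizable for all $s$. This remains true if they are multiplied by a nonzero constant.
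\item[(b)] For such fields there are $N$, $c>0$ and smooth families $P_s\in\cP_N$ and $K_s\in L(Y,\R^m)$ with
\begin{equation}\label{LMI}
\langle(A_s+BK_s)y,P_sy\rangle\le-c\|y\|_1^2\qquad(y\in Y_1,\ s\in[0,1]).
\end{equation}
If the pair $P=I$, $Ky=-g$ satisfies such an inequality at $s=1$, we may take $(P_1,K_1)$ to be this pair.
\end{itemize}
\end{lemma}

\begin{proof}
\noindent\underline{1st Part: One value of $s$.}
We use the Hautus criterion \cite{BDDM}. For an analytic generator with compact resolvent and a bounded $B$, the pair $(A_s,B)$ is exponentially stabilizable by a bounded feedback if and only if no eigenvector of $A_s^*$ with eigenvalue in $\{\operatorname{Re}\lambda\ge0\}$ lies in $\ker B^*$.

Extend all pairings complex bilinearly, and let $(\varphi,\eta)$ be such an eigenvector. The condition $B^*(\varphi,\eta)=0$ reads $\eta_j=(\Phi_j,\varphi)$. Hence $\varphi\ne0$, and the eigenvalue equation gives
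\begin{equation}\label{Haut}
\fa_s(v,\varphi)=\lambda(v,\varphi)\qquad\text{for all }v\in H_1\text{ and for }v=\Phi_1,\dots,\Phi_m .
\end{equation}
The equations with $v\in H_1$ say that $\varphi$ is an eigenfunction of the adjoint Oseen operator. This operator has finitely many eigenvalues with $\operatorname{Re}\lambda\ge0$, each of finite multiplicity.

Suppose that $\varphi\in H_1$ satisfies \eqref{Haut} for all $v\in H_1$ and for \emph{all} divergence-free $v\in C^\infty_c(O)$. Extend $\varphi$ by zero and extend $r_s$ smoothly. On the connected open set $\Omega\cup O$, the field $\varphi$ is divergence-free and of class $H^1$, and the distribution
\[
\nu\Delta\varphi+(r_s\cdot\nabla)\varphi-\sum_i\varphi_i\nabla(r_s)_i-\lambda\varphi
\]
has zero curl. Put $\varpi_{ij}=\partial_i\varphi_j-\partial_j\varphi_i$. Then $\Delta\varphi_j=\sum_i\partial_i\varpi_{ij}$, and $\nu\Delta\varpi+(r_s\cdot\nabla)\varpi$ is a linear expression in $\varphi$ and $\nabla\varphi$ with smooth coefficients. By interior elliptic regularity $\Xi=(\varphi,\varpi)$ is smooth, and $|\Delta\Xi|\le C(|\Xi|+|\nabla\Xi|)$. By Aronszajn's theorem \cite{Aro}, a vector function that satisfies this inequality on a connected open set and vanishes on a nonempty open subset is zero. Since $\Xi=0$ on $O\setminus\overline\Omega$, we get $\varphi=0$.

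The eigenspaces in question are finite-dimensional, so finitely many fields $\Phi_j$ already exclude nonzero solutions of \eqref{Haut} with $\operatorname{Re}\lambda\ge0$. This property survives rescaling or enlarging the family.

\smallskip\noindent\underline{2nd Part: A quadratic functional.}
Fix $s$ and let $K$ be such that $A_s+BK$ generates an exponentially stable semigroup $S(t)$. Analyticity and the form inequality give $\|S(t)^*\|_{L(Y,Y_1)}\le Ct^{-1/2}e^{-ct}$. Therefore $\Sigma=\int_0^\infty S(t)^*S(t)\,dt$ is nonnegative and belongs to $L(Y,Y_1)$. We have
\[
2\langle(A_s+BK)y,\Sigma y\rangle=-\|y\|^2,
\]
first on the domain of $A_s$ and then on $Y_1$ by density. Since $\langle(A_s+BK)y,y\rangle\le-c\|y\|_1^2+C\|y\|^2$, the operator $I+2C\Sigma$ satisfies \eqref{LMI} at this $s$.

Next, $\Sigma$ is compact on $Y_1$, $\Pi_N\to I$ strongly on $Y_1$, and $\|I-\Pi_N\|_{L(Y_1,Y)}\to0$. Hence $\Pi_N\Sigma\Pi_N\to\Sigma$ in $L(Y_1)$. For large $N$, the operator $P=I+2C\Pi_N\Sigma\Pi_N\in\cP_N$ therefore satisfies \eqref{LMI} at this $s$, with a smaller constant.

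\smallskip\noindent\underline{3rd Part: All values of $s$.}
The inequality just obtained persists for nearby $s$, and it implies stabilizability. Cover $[0,1]$ by finitely many such neighborhoods and take the union of the corresponding families of fields. This proves (a).

For (b), apply the 2nd Part to the resulting family. Set $Q=P^{-1}$ and $\tilde K=KQ$, as is usual for matrix inequalities. Up to the value of $c$, inequality \eqref{LMI} is equivalent to
\[
\langle A_sQz+B\tilde Kz,z\rangle\le-c\|z\|_1^2\qquad(z\in Y_1),
\]
whose left side is linear in $(Q,\tilde K)$. So finitely many local pairs $(Q,\tilde K)$ can be combined by a smooth partition of unity in $s$. For the last assertion, use the prescribed pair near $s=1$ and give it weight one at $s=1$.
\end{proof}

In the next lemma $s\in[0,1]$ is a frozen parameter. For a family $R(t,s,g)$, define $\rho$ by \eqref{rho}. The vector field for $y=(w,g)$ with input $\dot g=\bar f$, tested against $z=(\varphi,\eta)\in Y_1$, is
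\[
\cF(y,\bar f;z)=-\nu(\nabla w,\nabla\varphi)-b(w+R,w,\varphi)-b(w,R,\varphi)-\Big(\rho+\sum_j\bar f_j\partial_{g_j}R,\varphi\Big)+\bar f\cdot\eta .
\]

\begin{lemma}\label{l:def}
There is a family $R(t,s,g)$ with the properties in Definition \ref{d:act}, the parameter $\xi$ being replaced by $(s,g)\in[0,1]\times\R^m$, for which the following holds. There are smooth functions $\Theta>0$, $\tilde P\in\cP_N$, $K\in L(Y,\R^m)$ and $\ell\ge0$ of $(t,s)$, with the same period in $t$ as $R$, and constants $0<c_1\le C_1$, such that
\[
P=\Theta\tilde P,\qquad W=\langle Py,y\rangle+\ell,\qquad \dot W:=\partial_tW+2\cF(y,Ky;Py)
\]
satisfy, for all $y\in Y_1$,
\begin{gather}
c_1\|y\|^2\le\langle Py,y\rangle\le C_1\|y\|^2,\qquad \ell\le\frac{c_1^4}{64C_1^3},\qquad \ell(t,0)=0,\label{W1}\\
\dot W\le-c_1\|y\|_1^2+C_1\|y\|^3+\ell\qquad\text{for all }s,\label{W2}\\
\dot W\le-c_1\|y\|_1^2+\ell\qquad\text{for }s=1.\label{W3}
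\end{gather}
Under (A), all these objects can be chosen independent of $t$, with $R=r_s+\sum_j\tanh(g_j)\Phi_j$ and $\Phi_j$ as in Theorem \ref{t:clf}.
\end{lemma}

\begin{proof}
Write $\hat g_j=\tanh g_j$.

\smallskip\noindent\underline{1st Part: The estimate near a steady state.}
Let $r_s$ be steady solutions, let $\Phi,P_s,K_s$ be given by Lemma \ref{l:lin}, and let $R=r_s+\Phi\hat g$. With $\hat w=w+\Phi\hat g$ we have
\[
\cF(y,\bar f;z)=\langle A_sy+B\bar f,z\rangle+\fa_s(\Phi(\hat g-g),\varphi)+\sum_j\hat g_j^2\bar f_j(\Phi_j,\varphi)-b(\hat w,\hat w,\varphi).
\]
Take $\bar f=K_sy$ and $z=P_sy$. Then $\varphi=w+\varphi'$, where $\varphi'\in\Pi_NH$ and $\|\varphi'\|_{C^2}\le C\|y\|$. Hence
\[
|b(\hat w,\hat w,\varphi)|=|b(\hat w,\Phi\hat g,w)-b(\hat w,\varphi',\hat w)|\le C\|y\|^3 .
\]
Also $|\hat g_j-g_j|\le g_j^2$, $\hat g_j^2\le|g_j|$ and $|\fa_s(\Phi_j,\varphi)|\le C\|\varphi\|$. Thus \eqref{LMI} gives
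\begin{equation}\label{loc}
\cF(y,K_sy;P_sy)\le-c\|y\|_1^2+C\|y\|^3\qquad(y\in Y_1).
\end{equation}

\smallskip\noindent\underline{2nd Part: The construction under (A).}
Take the fields of Lemma \ref{l:lin}(a) and rescale them so that $\|\Phi_j\|_{C^2}\le\varepsilon_0\le1$. At $s=1$ we have $\|\rho\|\le C\varepsilon_0|g|$ and, because $|\hat g_j|\le1$, also $|b(w,\Phi\hat g,w)|\le C\varepsilon_0\|w\|^2$. By \eqref{ES} and Poincar\'e's inequality, for small $\varepsilon_0$,
\begin{equation}\label{glob}
\cF(y,-g;y)\le-(1-\theta)\nu\|\nabla w\|^2-|g|^2+C\varepsilon_0\|y\|^2\le-c\|y\|_1^2\qquad(y\in Y_1).
\end{equation}
The quadratic part of \eqref{glob} at $y=0$ shows that $P=I$, $Ky=-g$ satisfies \eqref{LMI} at $s=1$. Apply Lemma \ref{l:lin}(b) with this pair at $s=1$, and take $\tilde P=P_s$, $K=K_s$, $\Theta=1$, $\ell=0$. Then \eqref{loc} and \eqref{glob} give \eqref{W2} and \eqref{W3}.

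\smallskip\noindent\underline{3rd Part: Periodic reference flows in the general case.}
We build flows that carry $u_e$ rapidly out of $\Omega$ and later bring it back. The fraction of each period spent outside grows from $0$ to $1$ with $s$.

Write $u_e=\nabla\psi+v$ with $v=\Pi u_e$, and put $F_0=\Pi F$. The fields $v$ and $F_0$ are smooth, divergence-free and tangent to $\partial\Omega$. Each extends to a smooth, compactly supported, divergence-free field on $\R^n\times\T^{d-n}$. Indeed, the associated $(d-1)$-form is closed and its pullback to $\partial\Omega$ vanishes. By the Poincar\'e homotopy formula it has a smooth primitive on an inner collar of $\partial\Omega$. Extend this primitive smoothly across $\partial\Omega$, cut it off in an outer collar, and use its differential outside $\Omega$.

The field $G(x)=\int_{-\infty}^0F_0(x+\tau e_1)\,d\tau$ is smooth and divergence-free, and $\partial_1G=F_0$. Choose $L\ge1$ such that $v(\cdot-Xe_1)=0$ on $\overline\Omega$ for $X\ge L$. For $M\ge1$, let $v_M$ be a divergence-free trigonometric polynomial with
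\[
\|v_M-v\|_{C^2}\le M^{-2}\quad\text{on }\{x-Xe_1:\ x\in\overline\Omega,\ 0\le X\le L+1\}.
\]
A Fourier partial sum of $v$ on a large box has these properties.

Fix smooth functions $\alpha$ and $\varrho$ on $\R$ as follows: $0\le\alpha\le1$, $\alpha=1$ on $(-\infty,L]$ and $\alpha=0$ on $[L+1,\infty)$; $\varrho=0$ on $(-\infty,0]$, $0\le\varrho'\le1$ and $\varrho'=1$ on $[1,\infty)$. For a period $T\ge1$, define
\begin{gather}
\vartheta=\cos\frac{2\pi t}{T}+6s-3,\qquad X=\varrho(M\vartheta),\qquad \beta=(1-\alpha(X))\frac{X_t}{X_t^2+M^{4/3}},\notag\\
r=X_te_1+\tilde r,\qquad \tilde r=\alpha(X)\big(\nabla\psi+v_M(\cdot-Xe_1)\big)+(v-v_M)+\beta G.\label{ref}
\end{gather}
The fields $r(t,s)$ are divergence-free and lie in a finite-dimensional space. If $\vartheta\le0$, then $r=u_e$ and $r_t=0$. Since $|\beta|\le M^{-2/3}$ and $X\ge M\vartheta-1$, we have
\begin{equation}\label{rt}
\|\tilde r\|_{C^2}\le C\ \text{ always},\qquad \|\tilde r\|_{C^2}\le CM^{-2/3}\ \text{ if }M\vartheta\ge L+2,
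\end{equation}
with $C$ independent of $M$ and $T$.

Let $\rho_0$ be the residual \eqref{rho} of $r$. The terms $X_{tt}e_1$, $X_t\alpha'\nabla\psi$ and $X_t\alpha\nabla\partial_1\psi$ are gradients, and $(\partial_t+X_t\partial_1)v_M(x-Xe_1)=0$. Hence
\begin{equation}\label{res}
\rho_0=\Pi\Big[X_t\alpha'(X)v_M(\cdot-Xe_1)+X_t\partial_1(v-v_M)+\beta_tG+(X_t\beta-1)F_0+(\tilde r\cdot\nabla)\tilde r-\nu\Delta\tilde r\Big].
\end{equation}
The first two terms are $O(M^{-1})$, because $|X_t|\le2\pi M$ and $\alpha'$ is supported in $[L,L+1]$. Where $\alpha(X)\ne1$ we have $M\vartheta>1$, so that $X_t=M\vartheta_t$ and $X_{tt}=M\vartheta_{tt}$. Consequently $|\beta_t|\le|\alpha'(X)|+CM^{-1/3}$. Also $0\le X_t\beta\le1$. Thus $\|\rho_0\|$ is bounded independently of $M$.

Moreover, $\rho_0=0$ if $\vartheta\le0$. If $M\vartheta\ge L+2$ and $|\vartheta_t|\ge M^{-1/6}$, then $1-X_t\beta\le M^{-1/3}$, and \eqref{rt}, \eqref{res} give $\|\rho_0\|\le CM^{-1/3}$. For fixed $T$, the remaining times in $[0,T]$ form a set whose measure tends to zero as $M\to\infty$, uniformly in $s$. Therefore
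\begin{equation}\label{small}
\lim_{M\to\infty}\ \sup_{s\in[0,1]}\int_0^T\|\rho_0(t,s)\|^2dt=0 .
\end{equation}

\smallskip\noindent\underline{4th Part: Stabilization of the reference flows, uniformly in $M$.}
Apply Lemma \ref{l:lin} to the constant family $u_e$ to get $\Phi,P_0,K_0$. Fix smooth functions $\bar\omega,\kappa:\R\to[0,1]$ such that $\bar\omega=1$ on $(-\infty,-1]$, $\bar\omega=0$ on $[0,\infty)$, $\kappa=1$ on $[-1,1]$, and $\kappa=0$ outside $[-2,2]$. For $\varepsilon\in(0,1)$ put $\omega=\bar\omega(\vartheta/\varepsilon)$ and
\[
R=r+\omega\,\Phi\hat g,\qquad \tilde P=\omega P_0+(1-\omega)I,\qquad Ky=\omega K_0y-(1-\omega)g,\qquad \tilde W=\langle\tilde Py,y\rangle .
\]
Since $\vartheta\le-2$ for $s=0$, we have $R(t,0,0)=u_e$. The other properties required of $R$ are clear from \eqref{ref}.

We claim that there are $c_0,C_0>0$, independent of $\varepsilon,T,M$, such that for $M$ large in terms of $\varepsilon$,
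\begin{equation}\label{claim}
\partial_t\tilde W+2\cF(y,Ky;\tilde Py)\le-c_0\|y\|_1^2+\mu\tilde W+C_0\mathbf 1_{\{\vartheta<0\}}\|y\|^3+C_0\|\rho_0\|^2,
\end{equation}
where $\mu=C_0\,\kappa(\vartheta/\varepsilon)(1+|\vartheta_t|/\varepsilon)$. There are three cases.

If $\vartheta\le-\varepsilon$, then $R=u_e+\Phi\hat g$ and $\omega_t=0$, so \eqref{claim} follows from \eqref{loc}.

If $-\varepsilon<\vartheta<0$, then $R=u_e+\omega\Phi\hat g$ and $\|\rho\|\le C(1+|\omega_t|)|g|$. Write the first component of $\tilde Py$ as $w+\varphi'$, as in the 1st Part. Then
\[
-\nu(\nabla w,\nabla(w+\varphi'))-b(w+R,w,w+\varphi')=-\nu\|\nabla w\|^2+\nu(w,\Delta\varphi')+b(w+R,\varphi',w).
\]
All other terms on the left of \eqref{claim} are bounded by $C(1+|\omega_t|)\|y\|^2$. So the left side is at most $-2\nu\|\nabla w\|^2+C(1+|\omega_t|)\|y\|^2+C\|y\|^3$. Since $|\omega_t|\le C|\vartheta_t|/\varepsilon$ and $\kappa(\vartheta/\varepsilon)=1$, we obtain \eqref{claim}.

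If $\vartheta\ge0$, then $R=r$, $\tilde P=I$ and $Ky=-g$. The large uniform velocity $X_te_1$ drops out, and the left side of \eqref{claim} equals
\[
-2\nu\|\nabla w\|^2-2b(w,\tilde r,w)-2(\rho_0,w)-2|g|^2 .
\]
For $\vartheta\le\varepsilon$ we bound the second term by $C\|w\|^2$ and include it in $\mu\tilde W$. For $\vartheta>\varepsilon$ and $M\varepsilon\ge L+2$, it is at most $CM^{-2/3}\|w\|^2$ by \eqref{rt}, and is absorbed by the viscous term for large $M$. Young's inequality for the third term completes the proof of \eqref{claim}.

Let $\bar\mu(s)$ be the mean of $\mu(\cdot,s)$ over a period. The set $\{t\in[0,T]:|\vartheta|\le2\varepsilon\}$ has measure at most $C\sqrt\varepsilon\,T$. Since $\vartheta$ is monotone on each half period, $\int_0^T\kappa(\vartheta/\varepsilon)|\vartheta_t|\varepsilon^{-1}dt\le8$. Thus $\bar\mu\le C(\sqrt\varepsilon+T^{-1})$. We now fix $\varepsilon$ and $T$ so that $\bar\mu\tilde W\le\frac{c_0}{2}\|y\|^2$. Define
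\[
\Theta(t,s)=\exp\Big(-\int_0^t\big(\mu(\tau,s)-\bar\mu(s)\big)d\tau\Big),\qquad
\ell(t,s)=C_0\int_0^\infty e^{-\tau}\big(\Theta\|\rho_0\|^2\big)(t+\tau,s)\,d\tau .
\]
Both are smooth and $T$-periodic, and $\ell_t=\ell-C_0\Theta\|\rho_0\|^2$. For $W=\Theta\tilde W+\ell$, inequality \eqref{claim} gives
\[
\dot W\le-\tfrac12c_0\Theta\|y\|_1^2+C_0\Theta\mathbf 1_{\{\vartheta<0\}}\|y\|^3+\ell .
\]
For $s=1$ we have $\vartheta\ge2$. Since $\Theta$ and $\tilde P$ do not depend on $M$, we obtain \eqref{W2}, \eqref{W3} and the bounds on $P$ in \eqref{W1}, with $c_1$ and $C_1$ independent of $M$. For $s=0$ we have $\rho_0=0$, hence $\ell=0$. Finally, $\sup\ell\to0$ as $M\to\infty$ by \eqref{small}. A sufficiently large $M$ gives the bound on $\ell$ in \eqref{W1}.
\end{proof}

We now let the input $f_0=\dot a$ move the parameter $s$. The functional below has a well at $a=3$, where $s=1$, when the error is large. It has a well at $a=0$, where $s=0$, when the error is small. The transition takes place in a range of $W$ where $W$ decreases for every $s$.

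\begin{proof}[Proof of Theorem \ref{t:clf}]
Let $\bar s:\R\to[0,1]$ be smooth, with $\bar s(a)=0$ for $|a|\le1$ and $\bar s(a)=1$ for $|a|\ge2$. Substitute $s=\bar s(a)$ in the objects of Lemma \ref{l:def}. Then $R$ becomes an actuator map and $W$ an admissible functional. Put $\bar\cB=(\cB_1,\dots,\cB_m)$. By \eqref{L} and \eqref{B},
\begin{equation}\label{LW}
\cL W+Ky\cdot\bar\cB W=\dot W .
\end{equation}
Moreover $\cB_0W=\bar s'(a)\big(\partial_sW-(\partial_sR,W')\big)$, so there is $C_2$ such that
\begin{equation}\label{B0W}
|\cB_0W|\le C_2(1+W),\qquad \cB_0W=0\ \text{ unless }1<|a|<2 .
\end{equation}

\smallskip\noindent\underline{1st Part: Where $W$ decreases.}
Let $\delta=c_1^3/(8C_1^2)$, so that $\ell\le c_1\delta/(8C_1)\le\delta/2$. By \eqref{W1},
\begin{equation}\label{thr}
W\le2\delta\ \Rightarrow\ C_1\|y\|\le\frac{c_1}2,\qquad\quad
W\ge\delta\ \Rightarrow\ \|y\|^2\ge\frac{\delta}{2C_1}\ \Rightarrow\ \ell\le\frac{c_1}4\|y\|^2 .
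\end{equation}
Define the exceptional set
\[
\mathcal E=\{W<\delta,\ |a|>1\}\cup\{W>2\delta,\ |a|<2\}.
\]
Outside $\mathcal E$ there are three possibilities: $\delta\le W\le2\delta$; or $W<\delta$ and $s=0$; or $W>2\delta$ and $s=1$. In each case \eqref{W1}--\eqref{W3} and \eqref{thr} give the first of the following inequalities. The second follows from \eqref{W1} and \eqref{W2}.
\begin{equation}\label{dich}
\dot W\le-\frac{c_1}4\|y\|_1^2\ \text{ outside }\mathcal E,\qquad
\dot W\le-c_1\|y\|_1^2+C(1+W)^2\ \text{ everywhere}.
\end{equation}

\smallskip\noindent\underline{2nd Part: The functional.}
Let $j(a)=a^2/(1+a^2)$. Let $\chi$ be smooth and non-decreasing, equal to $0$ on $(-\infty,\delta]$ and to $1$ on $[2\delta,\infty)$. Let $\zeta$ be smooth, with $\zeta=0$ on $[-3,3]$, $a\zeta'(a)\ge0$ for all $a$, and $\zeta'(a)=2a$ for $|a|\ge4$. Put $c_2=\min_{1\le|a|\le5}|j'(a)|>0$ and $\Lambda=(C_2+1)/c_2$. Define
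\begin{equation}\label{V}
\Gamma=(1-\chi(W))\,j(a)+\chi(W)\big(1+j(a-3)\big),\qquad
V=(1+W)e^{\Lambda\Gamma}-1+\zeta(a).
\end{equation}
We regard $\Gamma$ and $V$ as functions of $(a,W)$ and denote their partial derivatives by subscripts. We have $j(a)\le\Gamma\le2$ and $\Gamma_W\ge0$, and $\Gamma_W=0$ for $W\notin(\delta,2\delta)$. Hence
\begin{equation}\label{VW}
1\le V_W=e^{\Lambda\Gamma}\big(1+\Lambda(1+W)\Gamma_W\big)\le C\qquad(W\ge0).
\end{equation}
In terms of $E=\|w\|^2$ we have $W=\Theta(E-\|\Pi_Nw\|^2)+\langle P\Pi_Ny,\Pi_Ny\rangle+\ell$. This is nonnegative and increasing in $E$ for $E\ge\|\Pi_Nw\|^2$. So $V$ is admissible.

The lower bound in \eqref{Vbound} follows from $V\ge W+\Lambda j(a)+\zeta(a)$. If $|a|\le1$ and $W\le\delta$, then $\ell=0$ and $\Gamma=j(a)$, which gives the upper bound. Elsewhere $\|y\|^2+a^2\ge c$ by \eqref{thr}, and the upper bound follows from $V\le C(1+\|y\|^2+a^2)$.

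\smallskip\noindent\underline{3rd Part: Lower bounds for $\cB_0V$.}
We have
\[
\cB_0V=\Lambda(1+W)e^{\Lambda\Gamma}\Gamma_a+\zeta'(a)+V_W\cB_0W .
\]
On $\mathcal E\cap\{|a|\le2\}$ we have $V_W=e^{\Lambda\Gamma}$, $\zeta'=0$ and $|\Gamma_a|\ge c_2$. So $|\cB_0V|\ge1+W$ there, by \eqref{B0W} and the choice of $\Lambda$. On the rest of $\mathcal E$ we have $W<\delta$, $|a|>2$ and $\cB_0W=0$. Since $j'(a)$ and $\zeta'(a)$ do not have opposite signs, $|\cB_0V|\ge\Lambda|j'(a)|+|\zeta'(a)|\ge c$ there. Thus
\begin{equation}\label{onE}
|\cB_0V|\ge c\,(1+W)\quad\text{on }\mathcal E .
\end{equation}
We also claim that, everywhere,
\begin{equation}\label{a}
a^2\le C\big(|\cB_0V|^2+\|y\|^2\big).
\end{equation}
If $|a|\ge4$, then $a\Gamma_a\ge0$ and $\cB_0W=0$, so $|\cB_0V|\ge2|a|$. If $|a|<4$ and $W\ge\delta$, use \eqref{thr}. If $1<|a|<4$ and $W<\delta$, use \eqref{onE}. If $|a|\le1$ and $W<\delta$, then $|\cB_0V|\ge\Lambda|j'(a)|\ge\Lambda|a|/2$. This proves \eqref{a}.

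\smallskip\noindent\underline{4th Part: The CLF inequality.}
By \eqref{dich}, \eqref{VW} and \eqref{onE}, $V_W\dot W\le-\frac{c_1}4\|y\|_1^2+C|\cB_0V|^2$ everywhere. Since $\cL V=V_W\cL W$ and $\bar\cB V=V_W\bar\cB W$, identity \eqref{LW} and Young's inequality give
\[
\cL V=V_W\dot W-Ky\cdot\bar\cB V\le-\frac{c_1}8\|y\|_1^2+C|\cB V|^2 .
\]
Adding a small multiple of \eqref{a} yields \eqref{CLF}. Under (A), neither $R$ nor $W$ depends on $t$, so neither does $V$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:shear}]
(i) For $M>0$, let $U_s$ solve the linear problem
\[
-\nu\Delta U_s+sM\partial_1U_s=F_d\ \text{ in }D,\qquad U_s=(1-s)U_0\ \text{ on }\partial D .
\]
It is uniquely solvable, and $U_s$ is smooth in $(s,x)$. The fields $r_s=sMe_1+U_se_d$ are steady solutions of \eqref{NS} with constant pressure, and $r_0=u_e$. Their traces lie in the span of the traces of $e_1$ and $u_e$.

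Comparison with $\pm\|F_d\|_\infty(x_1-\inf_Dx_1)/M$ gives $\|U_1\|_\infty\le\|F_d\|_\infty\operatorname{diam}(D)/M$. Since
\[
|b(w,r_1,w)|=|b(w,w,U_1e_d)|\le\|U_1\|_\infty\|w\|\,\|\nabla w\|,
\]
inequality \eqref{ES} holds for large $M$. For plane Poiseuille flow with $D=(0,1)$ we have $\|w\|\le\|\nabla w\|/\pi$, so any $M>|F_d|/(\pi\nu)$ suffices. This threshold is $8/\pi<3$ times the centerline speed $|F_d|/(8\nu)$.

(ii) Here $\Delta u_e=0$ and $(u_e\cdot\nabla)u_e$ is the gradient of a radial function. So we may take $r_s=(1-s)u_e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:stab}]
\noindent\underline{1st Part: Decay.}
Under \eqref{FB}, inequalities \eqref{Vbound} and \eqref{CLF} give
\begin{equation}\label{diss}
\cL V+f\cdot\cB V\le-c_*(\|\nabla w\|^2+\|w\|^2+|\xi|^2)\le-2\sigma V .
\end{equation}
Proposition \ref{p:chain}, applied to the admissible functional $e^{2\sigma t}V$, gives $V[t]\le e^{-2\sigma t}V[0]$. This implies \eqref{decay}.

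\smallskip\noindent\underline{2nd Part: Existence.}
For $k\ge N$, let $(\xi^k,w^k)$ solve the Galerkin system consisting of \eqref{weak} for $w^k,\varphi\in\Pi_kH$ and $\dot\xi^k=f^k=-\gamma\cB V(t,\xi^k,w^k)$, with initial state $(\xi^0,\Pi_kw^0)$. Since $V'(t,\xi^k,w^k)\in\Pi_kH$, the derivative of $V$ along this system is the left side of \eqref{diss}. Hence these solutions are global.

On each interval $[0,t_1]$, the sequence $w^k$ is bounded in $L^\infty(H)\cap L^2(H_1)$, and $\xi^k$ and $f^k$ are uniformly bounded. The forces $h^k$ are therefore bounded in $L^2(H)$, and $w^k_t$ is bounded in $L^{4/3}(H_1^*)$. By the Aubin--Lions and Arzel\`a--Ascoli theorems, a diagonal subsequence satisfies on each such interval:
\begin{itemize}
\item $\xi^k\to\xi$ uniformly;
\item $w^k\to w$ weakly in $L^2(H_1)$ and strongly in $L^2(H)$;
\item $w^k(t)\to w(t)$ weakly in $H$ for all $t$, and strongly for $t$ in a set $\cT\ni0$ of full measure.
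\end{itemize}
The limit $w$ is weakly continuous. Because $\cB V$ is continuous on $\R\times\R^{m+1}\times H$, we get $f^k\to f=-\gamma\cB V(t,\xi,w)$ boundedly and almost everywhere. Hence $h^k\to h$ weakly in $L^2(H)$. We can now pass to the limit in \eqref{weak}. The Galerkin energy identity and weak lower semicontinuity give \eqref{EI}.

\smallskip\noindent\underline{3rd Part: Uniqueness for $d=2$.}
Let $(\bar\xi,\bar w)$ be the difference of two closed-loop solutions with the same initial state, one of which is $(\xi,w)$. The map $\cB V$ is Lipschitz on bounded sets, uniformly in $t$. So the difference of the forces satisfies $\|\bar h\|\le C\|\nabla\bar w\|+C(1+\|\nabla w\|)|\bar\xi|$. In two dimensions we may test the difference equation with $\bar w$, and Ladyzhenskaya's inequality gives $|b(\bar w,w,\bar w)|\le C\|\nabla w\|\|\bar w\|\|\nabla\bar w\|$. Therefore
\[
\frac d{dt}\big(\|\bar w\|^2+|\bar\xi|^2\big)\le C(1+\|\nabla w\|^2)\big(\|\bar w\|^2+|\bar\xi|^2\big),
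\]
and Gronwall's lemma shows that the difference vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:opt}]
By \eqref{cost}, for every $f$,
\[
\cL V+f\cdot\cB V=-q-\frac{|f|^2}{2\gamma}+\frac{|f+\gamma\cB V|^2}{2\gamma}.
\]
Proposition \ref{p:chain} therefore gives
\begin{equation}\label{square}
V[t]+\int_0^t\Big(q+\frac{|f|^2}{2\gamma}\Big)\le V[0]+\frac1{2\gamma}\int_0^t|f+\gamma\cB V|^2 ,
\end{equation}
with equality under the energy equality. In closed loop the last integral vanishes, so $J\le V[0]$.

Now consider a solution that satisfies the energy equality, with any input. We may assume $J<\infty$. Since $q\ge2\sigma V$, the function $V[t]$ is integrable on $[0,\infty)$. Hence $V[t_k]\to0$ along some sequence $t_k\to\infty$. Equality in \eqref{square} gives $J\ge V[0]-V[t_k]$, and so $J\ge V[0]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:H1}]
We use the classical small-data theorem and weak-strong uniqueness for the no-slip Navier--Stokes equations (see \cite{Soh,Tem}; periodic directions do not affect the proofs). There are $\varepsilon_1,C>0$, depending on $\nu$ and $\Omega$, with the following property. Suppose that
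\[
\mathcal N:=\|\nabla w(\tau)\|^2+\int_\tau^\infty\|h\|^2\le\varepsilon_1 .
\]
Then every Leray--Hopf solution with force $h$ that satisfies the energy inequality from time $\tau$ is strong, belongs to $C([\tau,\infty);H_1)$, and satisfies $\|\nabla w(t)\|^2\le C\mathcal N$ for $t\ge\tau$.

We treat the closed-loop force \eqref{h} as an external input. By Proposition \ref{p:chain}, \eqref{diss} and the decay of $V$,
\begin{equation}\label{tail}
\int_\tau^\infty(\|\nabla w\|^2+|\xi|^2)\le Ce^{-2\sigma\tau}I_0^2
\end{equation}
for $\tau\in\cT$, and then for all $\tau\ge0$ by continuity. For $\tau\ge t_*-1$ we have $e^{-\sigma\tau}I_0\le1/\bar C$. If $\bar C$ is large, \eqref{decay} gives $\|w\|+|\xi|\le1$ on $[t_*-1,\infty)$. By \eqref{Vbound}, $\cB V(t,0,0)=0$. Hence on this interval $|f|\le C(\|w\|+|\xi|)$, and so $\|h\|\le C(\|\nabla w\|+|\xi|)$.

Given $t\ge t_*$, use \eqref{tail} to choose $\tau\in\cT\cap(t-1,t)$ with $\|\nabla w(\tau)\|^2\le Ce^{-2\sigma t}I_0^2$. Then $\mathcal N\le Ce^{-2\sigma t}I_0^2\le C/\bar C^2$, which is at most $\varepsilon_1$ for large $\bar C$. The result quoted above gives the continuity of $w$ in $H_1$ and the bound $\|\nabla w(t)\|\le Ce^{-\sigma t}I_0$. Together with \eqref{decay}, this proves \eqref{H1}.
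\end{proof}

\section{Conclusions}

Every smooth steady Navier--Stokes flow in the domains considered admits a global CLF under bounded boundary actuation with finitely many inputs. The associated LgV law stabilizes all Leray--Hopf solutions exponentially, at any Reynolds number, and it is inverse optimal in the sense of Theorem \ref{t:opt}.

Three questions remain open. We do not know whether (A) holds for every steady state; if it does, the feedback can always be made time-invariant. Our construction uses flow through the walls, so it does not settle global stabilization by purely tangential actuation or by actuation confined to a small patch. Finally, in three dimensions we neither exclude singularities before the time $t_*$ nor compare the cost with that of weak solutions which violate the energy equality.

\begin{thebibliography}{99}\small
\bibitem{AP} V. Andrieu, C. Prieur, Uniting two control Lyapunov functions for affine systems, IEEE Trans. Automat. Control 55 (2010).
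\bibitem{Aro} N. Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, J. Math. Pures Appl. 36 (1957).
\bibitem{BT} M. Badra, T. Takahashi, Stabilization of parabolic nonlinear systems with finite dimensional feedback or dynamical controllers: application to the Navier--Stokes system, SIAM J. Control Optim. 49 (2011).
\bibitem{BAK} A. Balogh, O. M. Aamo, M. Krstic, Optimal mixing enhancement in 3-D pipe flow, IEEE Trans. Control Syst. Technol. 13 (2005).
\bibitem{BLK} A. Balogh, W.-J. Liu, M. Krstic, Stability enhancement by boundary control in 2-D channel flow, IEEE Trans. Automat. Control 46 (2001).
\bibitem{BLT} V. Barbu, I. Lasiecka, R. Triggiani, Tangential boundary stabilization of Navier--Stokes equations, Mem. Amer. Math. Soc. 181 (2006).
\bibitem{BDDM} A. Bensoussan, G. Da Prato, M. C. Delfour, S. K. Mitter, Representation and Control of Infinite Dimensional Systems, 2nd ed., Birkh\"auser, 2007.
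\bibitem{Cor99} J.-M. Coron, On the null asymptotic stabilization of the two-dimensional incompressible Euler equations in a simply connected domain, SIAM J. Control Optim. 37 (1999).
\bibitem{Cor} J.-M. Coron, Control and Nonlinearity, American Mathematical Society, 2007.
\bibitem{CF} J.-M. Coron, A. V. Fursikov, Global exact controllability of the 2D Navier--Stokes equations on a manifold without boundary, Russian J. Math. Phys. 4 (1996).
\bibitem{CT} J.-M. Coron, E. Tr\'elat, Global steady-state controllability of one-dimensional semilinear heat equations, SIAM J. Control Optim. 43 (2004).
\bibitem{DCG} D. Darrow, E. Carlson, D. Goluskin, Quartic Lyapunov functions for global fluid stability, arXiv:2606.18232 (2026).
\bibitem{DSW} C. R. Doering, E. A. Spiegel, R. A. Worthing, Energy dissipation in a shear layer with suction, Phys. Fluids 12 (2000).
\bibitem{Fur} A. V. Fursikov, Stabilization for the 3D Navier--Stokes system by feedback boundary control, Discrete Contin. Dyn. Syst. 10 (2004).
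\bibitem{FI} A. V. Fursikov, O. Yu. Imanuvilov, Exact controllability of the Navier--Stokes and Boussinesq equations, Russian Math. Surveys 54 (1999).
\bibitem{GC} P. J. Goulart, S. Chernyshenko, Global stability analysis of fluid flows using sum-of-squares, Physica D 241 (2012).
\bibitem{IAF} V. Iligaray, D. Aballay, F. Fuentes, Improved global stability bounds for two-dimensional plane Poiseuille flow, arXiv:2604.23915 (2026).
\bibitem{Kal} R. E. Kalman, When is a linear control system optimal?, J. Basic Eng. 86 (1964).
\bibitem{KVK} I. Karafyllis, F. Vokos, M. Krstic, A complete inverse optimality study for a tank-liquid system, arXiv preprint (May 2024).
\bibitem{Kr26} M. Krstic, Fredholm backstepping with Heymann pre-feedback for linearized Navier--Stokes 2D channel, arXiv:2609.19331 (2026).
\bibitem{NSL} E. M. D. Ngom, A. S\`ene, D. Y. Le Roux, Global stabilization of the Navier--Stokes equations around an unstable equilibrium state with a boundary feedback controller, Evol. Equ. Control Theory 4 (2015).
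\bibitem{Ray} J.-P. Raymond, Feedback boundary stabilization of the two-dimensional Navier--Stokes equations, SIAM J. Control Optim. 45 (2006).
\bibitem{SJK} R. Sepulchre, M. Jankovi\'c, P. V. Kokotovi\'c, Constructive Nonlinear Control, Springer, 1997.
\bibitem{Soh} H. Sohr, The Navier--Stokes Equations: An Elementary Functional Analytic Approach, Birkh\"auser, 2001.
\bibitem{Tem} R. Temam, Navier--Stokes Equations: Theory and Numerical Analysis, North-Holland, 1977.
\bibitem{VK} R. Vazquez, M. Krstic, A closed-form feedback controller for stabilization of the linearized 2-D Navier--Stokes Poiseuille system, IEEE Trans. Automat. Control 52 (2007).
\bibitem{VTC} R. Vazquez, E. Tr\'elat, J.-M. Coron, Control for fast and stable laminar-to-high-Reynolds-numbers transfer in a 2D Navier--Stokes channel flow, Discrete Contin. Dyn. Syst. Ser. B 10 (2008).
\end{thebibliography}

\end{document}
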